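\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand\LL{\mathbb{L}}
\newcommand\Sc{\mathbb{S}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\B{\mathrm{B}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\Kst{K_0(\mathrm{Stck}_k)}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cV{\mathcal{V}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
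\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\fg{\mathfrak{g}}
\newcommand\two{\mathbf{2}}
\newcommand\three{\mathbf{3}}
\newcommand\eps{\varepsilon}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\pt[1]{\par\smallskip\noindent\textup{#1)}\ }

\begin{document}

\title{A counterexample to Noether's problem\\ with trivial motivic class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finite soluble group $G$ whose classifying stack has class $1$ in
Ekedahl's Grothendieck ring of complex algebraic stacks, although its invariant
fields $\C(V)^G$ are not stably rational, or even retract rational. The stack
$\B G$ is also mixed Tate, and the Sylow subgroups of $G$ have stably rational
invariant fields. This answers questions of Ekedahl and Totaro, and shows that
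the existence of a generic Galois extension over $\C$ cannot be tested one prime
at a time.
\end{abstract}

Ekedahl attached in \cite{Ek2} to a finite group $G$ the class $\{\B G\}$ of its
classifying stack in the Grothendieck ring of stacks of \cite{Ek1}. This class is
$1$ for the symmetric groups and differs from $1$ for the counterexamples of
Saltman and Bogomolov to Noether's problem (\cite{Sa1}, \cite{Bog}). The last
section of \cite{Ek2} raises the question whether triviality in the Grothendieck
ring forces the quotient $V/G$ of a faithful representation to be stably
rational. Totaro \cite[\S9]{To} later placed $\{\B G\}=1$ and stable rationality
in a list of six properties, which also includes the mixed Tate property of
$\B G$, and asked whether they are equivalent. Further evidence was collected in
\cite{Ma}, \cite{Sc1} and \cite{Sc2}.

We shall prove that \emph{there is a group $G$ of order $2^a3^b$ such that, over
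any algebraically closed field of characteristic zero, $\{\B G\}=1$, $\B G$ is
mixed Tate, the Sylow subgroups of $G$ have stably rational invariant fields,
and yet $V/G$ is not retract rational for any faithful representation $V$}
(Theorems \ref{class}, \ref{Sylow} and \ref{irrational}). In particular the five
motivic properties in Totaro's list, even taken together, do not imply the
sixth.

An obstruction which is compatible with transfers cannot detect such a group, so
we make the primes $2$ and $3$ work together. A $G$-torsor gives a quaternion
algebra and a collection of cubic Kummer classes. At a valuation of residue
characteristic $3$ where the reduction of the algebra is non-split, copies of the
binary octahedral group built into $G$ force the reductions of the Kummer classes
to satisfy certain multiplicative relations. These relations determine a point on
a product of two curves of genus one, and that point in turn determines the
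reduction of the algebra. Along a rational curve neither of the two can therefore
begin to move. The octahedral group plays here the role that non-abelian gerbes
play in Florence's homogeneous spaces with a zero-cycle of degree one and no
rational point \cite{Fl}. Recovering a variety from Steinberg relations is an idea
of Bogomolov and Tschinkel \cite{BT}; see \cite{OA} for a version modulo the
characteristic. The use of differential forms after reduction modulo $p$ goes back
to \cite{BK} and \cite{Ko}. It is applied to Noether's problem in \cite{AV} and to
$R$-equivalence in \cite{A1}.

The computation of $\{\B G\}$ comes first, and it has to proceed without any
parametrisation of $V/G$. Ganz (\cite{Ga}; we follow the account in
\cite[\S2]{BL}) observed that an isomorphism of permutation lattices yields a
relation in the Grothendieck ring of varieties, up to a factor which is a
polynomial in the class of the affine line. We show that in the ring of stacks
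this factor can be removed. We then compute the contribution of the octahedral
group by counting an incidence variety in two ways and cancelling, somewhat as in
\cite{Bor}. After that we define $G$, find its class, and prove non-rationality.
The last section draws some consequences.

\section{Preliminaries}

The base field $k$ is algebraically closed of characteristic zero, and stacks are
algebraic, of finite type over $k$ and with affine stabilisers. For a finite group
$\Phi$ let $K(\Phi)$ be the group generated by the classes $\{\cX\}$ of stacks over
$\B\Phi$, subject to $\{\cX\}=\{\cY\}+\{\cX\setminus\cY\}$ for $\cY$ closed in $\cX$
and $\{\cV\}=\{\cX\times\A^n\}$ for a vector bundle $\cV\to\cX$ of rank $n$. We
write $\{\cX\}_\Phi$ when the base needs to be named, and $\{Z\}$ for the class of
$[Z/\Phi]$ when $Z$ is a $\Phi$-variety. The fibre product over $\B\Phi$ makes
$K(\Phi)$ a ring, and $K(1)$ is Ekedahl's ring $\Kst$. A homomorphism
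$\Psi\to\Phi$ gives a pullback $K(\Phi)\to K(\Psi)$, which is a ring homomorphism,
and a pushforward $K(\Psi)\to K(\Phi)$, which is $K(\Phi)$-linear. If $\Psi\to\Phi$
is surjective, then
$\B\Psi\times_{\B\Phi}\B\Psi'=\B(\Psi\times_\Phi\Psi')$ for every $\Psi'\to\Phi$.
Put $\LL=\{\A^1\}$. By \cite[Thm.\ 1.2]{Ek1} all these rings are algebras over
\[
\Sc:=\Z[\LL,\ \LL^{-1},\ (\LL^n-1)^{-1}\ (n\ge1)].
\]

Let $A(\Phi)$ be the Burnside ring of finite $\Phi$-sets. It maps to $K(\Phi)$, and
an element of it is determined by its marks, the numbers of fixed points of the
subgroups of $\Phi$. For a finite $\Phi$-set $X$ we regard $T_X:=\Gm^X$ as a torus
over $\B\Phi$. The first part of the next lemma is known (cf.\ \cite{Ro},
\cite[Lemma 2.2]{BL}).

\begin{lemma}\label{tori}
Let $X$ be a finite $\Phi$-set.
\pt{i} There is a polynomial $\tau_X\in A(\Phi)[\LL]$ whose mark at a subgroup
$\Psi$ is $\prod_o(\LL^{|o|}-1)$, the product over the $\Psi$-orbits on $X$. We
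have $\{\cY\}=\tau_X\{\cX\}$ for every $T_X$-torsor $\cY\to\cX$ over $\B\Phi$, and
$\tau_X=\{T_X\}$ is invertible in $K(\Phi)$.
\pt{ii} If $M$ is the kernel of a $\Phi$-equivariant isogeny $T_X\to T_X$, then
$\{\B(M\rtimes\Phi)\}_\Phi=1$.
\end{lemma}

\begin{proof}
A $T_X$-torsor is a line bundle on the étale cover of $\cX$ defined by $X$. Its
direct image is a vector bundle of rank $|X|$, which we stratify by the support of
a vector. The stratum belonging to the orbit of a subset $I\subseteq X$ with
stabiliser $\Phi_I$ is a $T_I$-torsor over $\cX\times_{\B\Phi}\B\Phi_I$, and for
$I=X$ it is $\cY$. Define $\tau_X$ recursively by
$\LL^{|X|}=\sum_I\operatorname{Ind}_{\Phi_I}^\Phi\tau_I$, the sum being over orbit
representatives. The formulas for $\{\cY\}$ and for the marks follow by induction
on $|X|$. The universal torsor $\B\Phi\to\B(T_X\rtimes\Phi)$ shows that $\tau_X$ is
invertible. For ii), note that $[(T_X/M)/\Phi]\cong[T_X/\Phi]$ is a $T_X$-torsor
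over $\B(M\rtimes\Phi)$.
\end{proof}

We shall want to keep track of motives as well as classes. Among the stacks over
$\B\Phi$ that are quotients of quasi-projective schemes by finite groups, say that
one is \emph{built from} a given collection if it lies in the smallest class which
contains the collection and has the following two properties.
\begin{itemize}
\item If $\cY$ is closed in $\cX$ and two of $\cX$, $\cY$, $\cX\setminus\cY$ are in
the class, then so is the third.
\item If $\cV\to\cX$ is a vector bundle of positive rank and one of $\cX$, $\cV$,
$\cV\setminus0$ is in the class, then so are the other two.
\end{itemize}
This notion is compatible with base change. The projective bundle of a vector
bundle is built from its base and has the expected class. The same then holds for
a torsor under a vector bundle, which is the difference of two projective bundles.

Totaro defines the compactly supported motive of a quotient stack, and hence what
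it means for the stack to be mixed Tate; we use integral coefficients. We need the
following from \cite[\S8]{To}: the localisation triangle, invariance under vector
bundles up to a Tate twist, and the fact that the total space of a $\GL_n$-torsor
is mixed Tate if and only if the base is. They imply that a stack built from mixed
Tate stacks is mixed Tate. Indeed, the only point to check is the passage from
$\cV\setminus0$ to $\cX$, and the frame bundle of $\cV$ is obtained from
$\cV\setminus0$ by repeatedly taking the complement of a subbundle in a vector
bundle.

\begin{lemma}\label{projective}
\leavevmode
\pt{i} Let $\tilde\Phi\subset\GL_n$ be finite, let $\mu\subseteq\tilde\Phi$ be a
group of scalars, and put $\Phi=\tilde\Phi/\mu$ and $e=\{\B\tilde\Phi\}_\Phi$. Each
of $\B\tilde\Phi$ and $[\PP^{n-1}/\Phi]$ is built from the other, and
$\{[\PP^{n-1}/\Phi]\}=(1+\LL+\dots+\LL^{n-1})e$. If the Brauer class of
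$[\PP^{n-1}/\Phi]\to\B\Phi$ vanishes on $\cX$, then $e\{\cX\}=\{\cX\}$. In
particular $e^2=e$.
\pt{ii} Let $\Psi\subset\PGL_2$ be finite with inverse image $\tilde\Psi$ in
$\SL_2$, and let $\Phi$ be a quotient of $\Psi$ which is cyclic or isomorphic to
$\Sigma_3$. Then $[\PP^1/\Psi]$ is built from finite $\Phi$-sets, and
$\{\B\tilde\Psi\}_\Phi=1$.
\end{lemma}

\begin{proof}
The stack $[(\A^n\setminus0)/\tilde\Phi]$ is the complement of the zero section in
a vector bundle over $\B\tilde\Phi$, and it is a torsor under $\Gm/\mu\cong\Gm$ over
$[\PP^{n-1}/\Phi]$. This gives the first assertions of i). If the Brauer class
vanishes on $\cX$, then the pullback of $[\PP^{n-1}/\Phi]$ is the projective bundle
of a vector bundle on $\cX$, which gives the rest.

In ii) write $\Phi=\Psi/\Psi_0$. The map $[\PP^1/\Psi]\to[(\PP^1/\Psi_0)/\Phi]$ is an
isomorphism outside finitely many orbits. Over each of these it is, on reduced
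substacks, the map of classifying stacks given by a surjection of cyclic groups, to
which i) applies with $n=1$. As $\Phi$ has trivial Schur multiplier, its action on
$\PP^1/\Psi_0\cong\PP^1$ comes from a linear one. So $[\PP^1/\Psi]$ is built from
finite $\Phi$-sets and has class $\LL+1$ in $K(\Phi)$, and we conclude by i).
\end{proof}

From now on $\Gamma\subset\PGL_2$ is a fixed Klein four-group. Its normaliser is
the octahedral group $\Sigma_4$, and $\tilde\Gamma\subset\SL_2$ is a quaternion
group. We put
\[
\cC:=[\PP^1/\Gamma],\qquad \eps:=\{\B\tilde\Gamma\}_\Gamma=\{\cC\}/(\LL+1),
\]
and we also write $\eps$ for the pullback of this idempotent along any
homomorphism to $\Gamma$. By Lemma \ref{projective},
\begin{equation}\label{kill}
(1-\eps)\{\cX\}=0\quad\text{if $\cX\to\B\Gamma$ factors through $\cC$ or through
$\B\Gamma'$ with $\Gamma'\subsetneq\Gamma$.}
\end{equation}
The pushforwards of $1$ and of $\eps$ from $K(\Gamma)$ to $\Kst$ are $\{\B\Gamma\}$
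and $\{\B\tilde\Gamma\}$, and the two lemmas show that both are equal to $1$.

\section{Permutation lattices}

If the permutation lattices of two $\Phi$-sets are isomorphic, then so are their
tori. Following Ganz, we turn this into a statement about the sets themselves.

\begin{proposition}\label{Gassmann}
If $X$ and $Y$ are finite $\Phi$-sets with $\Z[X]\cong\Z[Y]$ as $\Phi$-modules, then
$\{X\}=\{Y\}$ in $K(\Phi)$.
\end{proposition}

\begin{proof}
The differences $X-Y$ of all such pairs form an ideal $J$ of $A(\Phi)$. Choose pairs
$(X_i,Y_i)$ whose differences $j_1,\dots,j_m$ generate $J$ as an abelian group. Put
$u=\LL^{-1}$. Comparing marks shows that the polynomial $u^{|X|}\tau_X\in A(\Phi)[u]$
is the inverse of the power series $\sum_n(\operatorname{Sym}^nX)u^n$. Since
$\Z[\operatorname{Sym}^nX]=\operatorname{Sym}^n\Z[X]$, the series for $X_i$ and $Y_i$
agree modulo $J$, and hence so do their inverses. Looking at the terms of degree at
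most one we find
\[
u^{|X_i|}(\tau_{Y_i}-\tau_{X_i})=u\sum_lb_{il}(u)\,j_l
\]
for a matrix $b$ over $\Z[u]$ with $b(0)$ the identity. The left hand side vanishes
in $K(\Phi)$ because $T_{X_i}\cong T_{Y_i}$. Thus the image of $J$ in $K(\Phi)$ is
annihilated by $\delta(u):=\det b(u)$, and $\delta(0)=1$.

Now let $Z$ be a cyclic group of prime order $\ell\nmid|\Phi|$, acting on itself by
translation. Every subgroup of $\Phi\times Z$ is of the form $\Psi$ or
$\Psi\times Z$, so comparing marks gives
\[
(\ell-Z)\,\tau_{X\times Z}(\LL)=(\ell-Z)\,\tau_X(\LL^\ell)
\quad\text{in }A(\Phi\times Z)[\LL].
\]
We have $T_{X_i\times Z}\cong T_{Y_i\times Z}$, and the pushforward of $\ell-\{Z\}$ to
$K(\Phi)$ is $\ell\{\B Z\}-1=\ell-1$. Hence $\ell-1$ annihilates
$\tau_{Y_i}(\LL^\ell)-\tau_{X_i}(\LL^\ell)$ in $K(\Phi)$, and so
$(\ell-1)\delta(u^\ell)$ annihilates the image of $J$.

It is now enough to see that $\delta(u)$ and the $(\ell-1)\delta(u^\ell)$ generate
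the unit ideal of $\Sc$. Suppose that they all vanish in some residue field of
$\Sc$. There $u$ is neither zero nor a root of unity, but it is algebraic over the
prime field. So the characteristic is zero, and the $u^\ell$ are infinitely many
distinct roots of $\delta$, which is absurd.
\end{proof}

Let $U$ be the non-abelian group of order $27$ and exponent $3$. Put
$\Pi_2=\tilde\Gamma$ and $\Pi_3=U$, and for $p=2,3$ let $\Lambda_p\cong\F_p^2$ be the
abelianisation of $\Pi_p$, so that $\Lambda_2=\Gamma$. As in \cite[\S2]{BL} we
consider the $\Lambda_p$-sets
\[
X_p=\Lambda_p\amalg(p\text{ fixed points}),\qquad
Y_p=\coprod_{|D|=p}\Lambda_p/D.
\]
After inverting $p$, both permutation lattices become the sum of $p+1$ trivial
modules and the augmentation kernels of the $\Lambda_p/D$. So there is an
equivariant injection $f_p\colon\Z[X_p]\to\Z[Y_p]$ whose cokernel is a finite
$p$-group. We let $\Xi_p:=\Pi_p\times\Lambda_p$ act on these sets through
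$(g,\lambda)\mapsto\bar g-\lambda$. For any subgroup $D\subseteq\Lambda_p$ the
stabiliser of a point of $\Lambda_p/D$ is then $\Pi_p\times_{\Lambda_p/D}\Lambda_p$.
Consequently the pushforward of $\{\Lambda_p/D\}$ along the second projection
$\Xi_p\to\Lambda_p$ is the pullback of $\{\B\Pi_p\}_{\Lambda_p/D}$.

\begin{corollary}\label{odd}
Let $\Phi\to\Gamma$ be a homomorphism and let $X$, $Y$ be finite $\Phi$-sets. If there
is an equivariant injection $g\colon\Z[X]\to\Z[Y]$ with cokernel of odd order, then
$(1-\eps)\{X\}=(1-\eps)\{Y\}$ in $K(\Phi)$.
\end{corollary}

\begin{proof}
Put $f=f_2$. There are integers $a$, $b$ with $a+b=1$ for which $f'=af^{-1}$ and
$g'=bg^{-1}$ are integral. As in \cite[Lemma 2.1]{BL}, the matrices
\[
\begin{pmatrix}g&f'\\f&-g'\end{pmatrix},\qquad
\begin{pmatrix}g'&f'\\f&-g\end{pmatrix}
\]
are mutually inverse maps between the $(\Phi\times\Xi_2)$-modules
$\Z[X_2\times X]\oplus\Z[Y_2\times Y]$ and $\Z[X_2\times Y]\oplus\Z[Y_2\times X]$. By
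the proposition, $(\{X_2\}-\{Y_2\})(\{X\}-\{Y\})=0$ in $K(\Phi\times\Xi_2)$. We push
this forward to $\Phi\times\Gamma$. By Lemma \ref{projective}\,ii) the first factor
becomes $\eps+2-3$. It remains to pull back along the graph
$\Phi\to\Phi\times\Gamma$.
\end{proof}

In the wreath products $\Psi\wr\Gamma=\Psi^4\rtimes\Gamma$ below, $\Gamma$ permutes
the four factors regularly.

\begin{proposition}\label{Heisenberg}
\leavevmode
\pt{i} For every non-zero subgroup $D\subseteq\Lambda_3$ the class of
$\B(U\wr\Gamma)$ in $K((\Lambda_3/D)\wr\Gamma)$ is $1$. In particular
$\{\B(U\wr\Gamma)\}_\Gamma=1$.
\pt{ii} In $K(\Lambda_3\wr\Gamma)$ we have $(1-\eps)\{\B(U\wr\Gamma)\}=1-\eps$.
\end{proposition}

\begin{proof}
If $|D|=3$, then $U=M\rtimes(\Lambda_3/D)$, where a generator $\sigma$ of
$\Lambda_3/D$ acts on $M=\F_3^2$ by a Jordan block. Let $\sigma$ permute the
coordinates of $\Gm^3$ cyclically. Then $M$ is the kernel of the isogeny
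\[
\Gm^3\times\Gm\to\Gm^3\times\Gm,\qquad (x,s)\mapsto(s\,\sigma(x)/x,\ x_1x_2x_3).
\]
Lemma \ref{tori}\,ii), applied to the product of four copies of it, proves i) for
$|D|=3$. Applied to the third power map of $\Gm^4$ it gives
$\{\B(\Z/3\wr\Gamma)\}_\Gamma=1$, and the case $D=\Lambda_3$ follows by pushing
forward.

For ii) we apply Corollary \ref{odd} to the $(\Xi_3\wr\Gamma)$-sets $X_3^4$ and
$Y_3^4$ and the map $f_3^{\otimes4}$. If the four coordinates of a point do not lie in
a single $\Xi_3$-orbit, then its stabiliser does not map onto $\Gamma$, and its orbit
may be discarded by (\ref{kill}). The remaining orbits are the $(\Lambda_3/D)^4$, one
for each orbit $\Lambda_3/D$ in $X_3$ or $Y_3$. The pushforward of such an orbit to
$\Lambda_3\wr\Gamma$ is the pullback of
$\{\B(U\wr\Gamma)\}_{(\Lambda_3/D)\wr\Gamma}$. Using i) we obtain
$(1-\eps)(\{\B(U\wr\Gamma)\}+3)=4(1-\eps)$.
\end{proof}

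\section{The octahedral group}

Let $E$ be the image of $\tilde\Gamma\times\tilde\Sigma_4$ in $\GL(M_2)$, where
$(g,h)$ acts on $2\times2$ matrices by $m\mapsto gmh^{-1}$. Then
$E/{\pm1}=\Gamma\times\Sigma_4$, and the quotient map $\Sigma_4\to\Sigma_3$ gives a
surjection $E\to\Gamma\times\Sigma_3$ whose kernel is a quaternion group. For a
character $\chi\colon\Gamma\to\pm1$ put
\[
\Delta_\chi=\{(\gamma,\sigma)\in\Gamma\times\Sigma_3:
\operatorname{sign}(\sigma)=\chi(\gamma)\}.
\]
This group acts transitively on the set $\three$ with elements $1,2,3$. We identify
$\Gamma$ with the stabiliser of $3$, so that $\Delta_\chi=\mu_3\rtimes\Gamma$ with
$\Gamma$ acting through $\chi$, and we write $\two$ for the $\Gamma$-set with elements
$1,2$. Let $E_\chi\supset P_\chi$ be the inverse images in $E$ of
$\Delta_\chi\supset\Gamma$. Our aim is to determine the shape of the class of
$\B E_\chi$ in $K(\Delta_\chi)$. We begin over $\B\Gamma$.

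Call a stack over $\B\Gamma$ \emph{elementary} if it is built from $\cC$ and the
$\B\Gamma'$ with $\Gamma'\subseteq\Gamma$, and call a $\Gamma$-variety elementary if
its quotient stack is.

\begin{lemma}\label{elementary}
\leavevmode
\pt{i} An elementary stack $\cX$ is mixed Tate, and
$(1-\eps)\{\cX\}\in(1-\eps)\Sc$.
\pt{ii} A fibre product over $\B\Gamma$ of elementary stacks is elementary.
\pt{iii} If $\cY\to\cX$ is a $T_\two$-torsor, then $\cY$ is elementary if and only if
$\cX$ is.
\end{lemma}

\begin{proof}
It suffices to check i) and ii) for the generators. The $\B\Gamma'$ are mixed Tate by
Kummer theory, and $\cC$ is the union of a thrice punctured $\PP^1$ and three copies
of $\B\mu_2$. The second half of i) follows from (\ref{kill}). A fibre product of two
generators is either a disjoint union of generators or the projective bundle of a
vector bundle over a generator, which gives ii). Part iii) is clear if $\chi$ is
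trivial. Otherwise, if $\cX$ or $\cY$ is elementary, then so is
$\cX'=\cX\times_{\B\Gamma}\B(\ker\chi)$, by ii) and because $T_\two$ splits over
$\B(\ker\chi)$. There is a vector bundle $\cV$ of rank two on $\cX$ such that
$\cV\setminus0$ is the union of $\cY$ and a $\Gm$-torsor over $\cX'$, and iii)
follows.
\end{proof}

Let $\fg$ be the Lie algebra of $\PGL_2$ with its invariant form
$\langle\ ,\ \rangle$. The conic of isotropic lines in $\fg$ is $\PP^1$ with its usual
action. Let $O$ be the variety of ordered triples of mutually orthogonal
non-isotropic lines in $\fg$. It is acted on by $\Gamma\times\Sigma_3$, and since
$\PGL_2=\mathrm{SO}(\fg)$ we have equivariantly $O=\PGL_2/\Gamma$, with
$\Sigma_3=\Sigma_4/\Gamma$ acting on the right. For the rest of the section we fix
$\chi$, and $\Gamma$ acts as a subgroup of $\Delta_\chi$. Thus on $\fg^\two$ it acts
both on $\fg$ and on the indices.

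\begin{lemma}\label{frames}
The $\Gamma$-varieties
$Z'=\{(x_1,x_2)\in\fg^\two:\langle x_1,x_2\rangle=0\}$ and $O$ are elementary. The
twist of $O$ by a $\Gamma$-torsor over any extension field of $k$ is stably rational.
\end{lemma}

\begin{proof}
The representation $\fg$ is the sum of the three non-trivial characters of $\Gamma$,
and $\fg^\two\cong\fg\oplus(\fg\otimes\chi)$. The isotypic components are mutually
orthogonal for the non-degenerate invariant quadratic form $\langle x_1,x_2\rangle$,
and those of dimension two are hyperbolic. So this quadratic space is
$(W\oplus W^*)\perp W_0$ with $W\ne0$ an isotropic subrepresentation, where $W_0=0$ if
$\chi$ is trivial and $W_0=1\oplus\chi$ otherwise. The part of $Z'$ where the
$W$-coordinate is non-zero is a torsor under a vector bundle over
$(W\setminus0)\times W_0$. The rest is the product of $W^*$ and the isotropic cone of
$W_0$, and that cone is a point or a pair of lines. Hence $Z'$ is elementary. Any
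twist of it is the cone of an isotropic form of rank six, and so is rational.

We now stratify $Z'$ in another way. If $x_1$ and $x_2$ are both isotropic, they lie
in a common isotropic line. This stratum is thus the union of the origin and the
complement of the zero section in a vector bundle over the conic. The stratum where
exactly one of them is isotropic is $\two\times Z''$, where $Z''$ consists of the
orthogonal pairs $(x,y)\in\fg\times\fg$ with $x$ isotropic and $y$ not. For $x=0$ the
vector $y$ runs through the complement of the isotropic cone, and for $x\neq0$ it
runs through $x^\perp\setminus kx$. These strata are therefore elementary. What
remains is a dense open subset of $Z'$ which is a $T_\two$-torsor over $O$. So $O$ is
elementary by Lemma \ref{elementary}\,iii), and its twists are stably birational to
those of $Z'$ by Hilbert's Theorem 90.
\end{proof}

\begin{proposition}\label{octahedral}
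Let $\phi_\chi$ be the class of $\B E_\chi$ in $K(\Delta_\chi)$.
\pt{i} $\eps\phi_\chi=\eps$.
\pt{ii} $(1-\eps)\phi_\chi=(1-\eps)(s+s'\{\three\})$ for some $s,s'\in\Sc$.
\pt{iii} The stack $\B P_\chi$ is elementary.
\end{proposition}

\begin{proof}
Over $\B(\Gamma\times\Sigma_4)$ we have two projective lines, one for each factor, and
the projective space $\PP(M_2)$. Let $\eps$, $\eps'$ and $\eps''=\{\B E\}$ be the
corresponding idempotents. Wherever two of the three Brauer classes vanish so does
the third, and hence $\eps\eps''=\eps\eps'\eps''=\eps\eps'$. By Lemma
\ref{projective}\,ii) the pushforward of $\eps'$ to $\Gamma\times\Sigma_3$ is $1$.
Pulling back to $\Delta_\chi$ gives i).

For the other two parts, Lemma \ref{projective}\,i) allows us to replace $\B E$ by
$[\PP(M_2)/(\Gamma\times\Sigma_4)]$. The invertible matrices give the open substack
$[O/(\Gamma\times\Sigma_3)]$, and those of rank one give $\cC\times[\PP^1/\Sigma_4]$.
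After base change to $\B\Gamma$ both become elementary, by Lemmas \ref{frames},
\ref{projective}\,ii) and \ref{elementary}\,ii). This proves iii). As the second piece
is killed by $1-\eps$, it remains to prove ii) with $\{O\}$ in place of $\phi_\chi$.

For $a,b\in K(\Delta_\chi)$ write $a\equiv b$ if
$(1-\eps)(a-b)\in(1-\eps)\Sc\{\three\}$. A $\Delta_\chi$-variety is $\equiv0$ if it maps
equivariantly to the conic, or if it is induced from an elementary $\Gamma$-variety.
The stratification by supports then shows that if a $\Delta_\chi$-variety $X$ is
elementary as a $\Gamma$-variety, any $T_\three$-torsor over it is
$\equiv(\LL^3-1)\{X\}$.

Let $Z\subset\fg^\three$ be the variety of triples of mutually orthogonal vectors, and
stratify it by the number of zero vectors and the number of isotropic vectors. The
non-zero isotropic vectors in a triple all span the same line, so the strata where
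there are any map to the conic. The other strata are the origin, two varieties
induced from elementary ones, and a $T_\three$-torsor over $O$. Hence
\begin{equation}\label{Z}
\{Z\}\equiv1+(\LL^3-1)\{O\}.
\end{equation}
Next let $Y\subset k^\three\times\fg^\three$ be the hypersurface
\[
\lambda_1\langle x_2,x_3\rangle+\lambda_2\langle x_1,x_3\rangle
+\lambda_3\langle x_1,x_2\rangle=0.
\]
It is a vector bundle of rank three over $Z$ and of rank two over
$\fg^\three\setminus Z$, so that
\begin{equation}\label{Y1}
\{Y\}=\LL^{11}+\LL^2(\LL-1)\{Z\}.
\end{equation}

We compute $\{Y\}$ again, this time stratifying by the support of $\lambda$. The
stratum $\lambda=0$ has class $\LL^9$. The stratum with one non-zero coordinate is
induced from $\Gm\times Z'\times\fg$, which is elementary. The stratum with two is
induced from the subvariety
$\langle\lambda_2x_1+\lambda_1x_2,x_3\rangle=0$ of $T_\two\times\fg^\two\times\fg$. This
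is a vector bundle both over the subbundle $\lambda_2x_1+\lambda_1x_2=0$ of
$T_\two\times\fg^\two\to T_\two$ and over its complement, so it is elementary too. On
the open stratum the substitution $x_i=\lambda_ix_i'$ gives an isomorphism with
$T_\three\times Y_1$, where $Y_1\subset k^\three\otimes\fg$ is the cone
$\sum_{i<j}\langle x_i',x_j'\rangle=0$.

The equation of $Y_1$ is the tensor product of the form on $\fg$ with the
non-degenerate form $z_1z_2+z_1z_3+z_2z_3$ on $k^\three$. Let $C'$ be the conic of
isotropic lines $l$ of the latter. As $\Delta_\chi$ acts on it through $\Sigma_3$, we
have $\{C'\}=\LL+1$. Divide $C'\times Y_1$ into three pieces. The piece where
$x'\in l\otimes\fg$ has class $\LL^3\{C'\}$. The piece where
$x'\in(l^\perp\otimes\fg)\setminus(l\otimes\fg)$ maps to the conic of $\fg$, since $x'$
gives a non-zero isotropic vector in $(l^\perp/l)\otimes\fg$. On the third piece the
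equation is a non-constant affine function along each coset of $l\otimes\fg$. It is
therefore a torsor under a vector bundle of rank two over the complement of
$(l^\perp/l)\otimes\fg$ in $(k^\three/l)\otimes\fg$, and has class
$\LL^2(\LL^6-\LL^3)\{C'\}$. Cancelling $\{C'\}$ we get
$(1-\eps)\{Y_1\}=(1-\eps)(\LL^8-\LL^5+\LL^3)$, and so
\begin{equation}\label{Y2}
\{Y\}\equiv\LL^9+(\LL^3-1)(\LL^8-\LL^5+\LL^3).
\end{equation}
Since $\LL$, $\LL-1$ and $\LL^3-1$ are units of $\Sc$, the formulas (\ref{Z}),
(\ref{Y1}) and (\ref{Y2}) give $\{O\}\equiv(\LL-1)(\LL^2-1)$.
\end{proof}

\section{A group with trivial class}

Let $S$ be the square of the Fermat quartic, so that
\[
k(S)=k(x_1,y_1,x_2,y_2),\qquad x_i^4+y_i^4=1.
\]
We identify $\Gamma$ with the group of sign changes of $y_1$ and $y_2$. For $s$ equal
to $x_i$ or $y_i$ put $s'=x_{3-i}$. Let $\cP$ be the set of the pairs of functions
\[
(s's^j,\ s)\quad(0\le j\le3)\qquad\text{and}\qquad(s',\ s^4),
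\]
where $s$ runs through $x_1,y_1,x_2,y_2$. Let $\cM$ be the set of the monomials $f$,
$g$ and $fg$ for $(f,g)\in\cP$, and let $\cF$ consist of $\cM$ together with the
functions $(1-f)/(1-fg)$ for $(f,g)\in\cP$. Put
\[
H:=U^\cF\wr\Gamma=Q\rtimes\Gamma,\qquad Q=(U^\cF)^4.
\]
The character group $\hat Q=\operatorname{Hom}(Q,\mu_3)$ is a free
$\F_3[\Gamma]$-module, with a basis consisting of two characters $\xi_f$, $\eta_f$ of
the copy of $U$ indexed by $f$, for each $f\in\cF$. Define a $\Gamma$-equivariant
homomorphism
\[
z_0\colon\hat Q\to k(S)^*/k(S)^{*3},\qquad \xi_f\mapsto f,\quad\eta_f\mapsto1-f,
\]
and let $N$ be its kernel. Choose an $\F_3$-basis $n_1,\dots,n_r$ of $N$ consisting of
eigenvectors for $\Gamma$, with characters $\chi_1,\dots,\chi_r$. Each
$n_j\colon Q\to\mu_3$ extends to a homomorphism $\pi_j\colon H\to\Delta_{\chi_j}$ which
is the identity on $\Gamma$. Our group is
\[
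G:=\{(h,e_1,\dots,e_r)\in H\times E_{\chi_1}\times\dots\times E_{\chi_r}:
e_j\text{ lies over }\pi_j(h)\text{ for all }j\}.
\]
It is an extension of $H$ by a product of $r$ quaternion groups, and it is soluble of
order $2^{3r+2}3^{12|\cF|}$. As an abstract group it may be taken independent of $k$,
since the construction takes place over $\overline{\mathbb{Q}}$.

\begin{theorem}\label{class}
We have $\{\B G\}=1$ in $\Kst$.
\end{theorem}

\begin{proof}
The class $\{\B G\}_H$ is the product of the pullbacks $\pi_j^*\phi_{\chi_j}$. For a
set $I$ of indices let $Q_I$ be the common kernel of the $n_j$ with $j\in I$, and put
$H_I=Q_I\rtimes\Gamma$. As the $n_j$ are linearly independent, the product of the
$H$-sets $\pi_j^*\three$ for $j\in I$ is $H/H_I$. By Proposition \ref{octahedral} there
are thus $s_I\in\Sc$ with $\{\B G\}_H=\eps+(1-\eps)\sum_Is_I\{H/H_I\}$, and so
\[
\{\B G\}_\Gamma=\eps\{\B H\}_\Gamma+(1-\eps)\sum_Is_I\{\B H_I\}_\Gamma .
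\]
The group $H$ is a fibre product over $\Gamma$ of copies of $U\wr\Gamma$. Proposition
\ref{Heisenberg} therefore gives $\{\B H\}_\Gamma=1$, and also
$(1-\eps)\{\B H\}_{\bar H}=1-\eps$ for $\bar H=H/[Q,Q]$. Since $H_I$ contains $[Q,Q]$, we
may pull the second formula back to $\bar H_I=H_I/[Q,Q]$ and push it forward to
$\Gamma$. The result is
\[
(1-\eps)\{\B H_I\}_\Gamma=(1-\eps)\{\B\bar H_I\}_\Gamma .
\]
Now $Q_I/[Q,Q]$ is a sum of one-dimensional $\F_3[\Gamma]$-modules, so $\bar H_I$ is a
fibre product over $\Gamma$ of groups $\Delta_\chi$. We have
$\{\B\Delta_\chi\}_\Gamma=1$, by Lemma \ref{tori}\,ii) applied to the isogeny
$(c_1,c_2)\mapsto(c_1^2/c_2,\,c_2^2/c_1)$ of $T_\two$. Hence
$\{\B G\}_\Gamma=\eps+s(1-\eps)$ with $s=\sum_Is_I$. Under the pushforward to $\Kst$
both $1$ and $\eps$ go to $1$, and the theorem follows.
\end{proof}

\begin{theorem}\label{Sylow}
The Sylow subgroups of $G$ have stably rational invariant fields. Their classifying
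stacks, and that of $G$, are mixed Tate.
\end{theorem}

\begin{proof}
A Sylow $3$-subgroup is isomorphic to $Q$, a power of $U$. The group $U$ has stably
rational invariant fields by \cite{CK}, and hence so has $Q$. By \cite{Pa} the stack
$\B U$ is mixed Tate. So is then the variety $\GL_3/U$, for a faithful representation
of dimension three, and so are its powers. A suitable power is an iterated
$\GL_3$-torsor over $\B Q$, and thus $\B Q$ is mixed Tate.

The inverse image $P$ of $\Gamma\subset H$ is a Sylow $2$-subgroup. It is the fibre
product of the $P_{\chi_j}$ over $\Gamma$, so $\B P$ is elementary and hence mixed Tate.
The group $P$ acts faithfully on $k[\Gamma]\oplus M_2^r$. The quotient maps to the
rational variety $k[\Gamma]/\Gamma$, and the generic fibre is birational to a product of
twists of $\GL_2/\tilde\Gamma$. Each factor is a $\Gm$-torsor over a twist of $O$, and is
stably rational by Lemma \ref{frames}.

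Finally, embed $G$ in some $\GL_n$. The quotients of $\GL_n$ by the two Sylow subgroups
are mixed Tate, and they are finite étale covers of $\GL_n/G$ of coprime degrees. The
compactly supported motive of $\GL_n/G$ is therefore a direct summand of the sum of
theirs. So $\GL_n/G$ is mixed Tate, and with it $\B G$.
\end{proof}

\section{Non-rationality}

We shall exhibit a $G$-torsor which cannot be joined to the trivial one by a rational
curve. A $G$-torsor over a field $F'\supseteq k$ induces a $\Gamma$-Galois algebra
\[
L=F'[\sqrt{a_1},\sqrt{a_2}],
\]
where $\Gamma$ acts on $\sqrt{a_i}$ as it does on $y_i$. It also induces a $Q$-torsor
over $L$, and so by Kummer theory a $\Gamma$-equivariant homomorphism
\[
z\colon\hat Q\to L^*/L^{*3}.
\]
The class of the central extension $U\to\Lambda_3$ is, up to sign, the cup product of
two basic characters. Hence the cubic symbols $(z(\xi_f),z(\eta_f))$ vanish in the
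Brauer group of $L$. Conversely, every equivariant $z$ for which they vanish comes from
an $H$-torsor, because a lifting of $L$ to $U^\cF\wr\Gamma$ is the same thing as a
$U^\cF$-torsor over $L$.

Choose an algebraically closed field $k_1\supseteq k$ with a surjective valuation
$v\colon k_1^*\to\R$ such that $v(3)>0$. (Extend the $3$-adic valuation to $k$, adjoin
variables with prescribed values, and take an algebraic closure.) Its residue field
$\kappa_1$ is algebraically closed of characteristic $3$. Put $w_i=y_i^2$ and
\[
L_0=k_1(x_1,y_1,x_2,y_2),\qquad F=L_0^\Gamma=k_1(x_1,w_1,x_2,w_2).
\]
As the Fermat quartic is smooth in characteristic $3$, the Gauss valuation of
$k_1(x_1,x_2)$ extends uniquely to $L_0$ and $F$. Their residue fields are
\[
\kappa'=\kappa_1(x_1,y_1,x_2,y_2),\qquad\kappa=\kappa_1(x_1,w_1,x_2,w_2).
\]
The functions $f$ and $1-f$ for $f\in\cF$ are units, and we use the same letters for
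their reductions. The quaternion algebra $(w_1,w_2)$ is non-split over $\kappa$: its
residue along the divisor $x_1=1$, $w_1=0$ is $w_2$, which has simple zeros.

\begin{lemma}\label{start}
There is a $G$-torsor $\cT_0$ over $F$ with $L=L_0$ and $z=z_0$.
\end{lemma}

\begin{proof}
The symbols $(f,1-f)$ vanish, so there is a homomorphism $\Gal(F)\to H$ with these
invariants. Since $z_0(n_j)=1$, its composite with $\pi_j$ factors through a section
$\gamma\mapsto(\gamma,\sigma(\gamma))$ of $\Delta_{\chi_j}\to\Gamma$. It suffices to lift
this section to $E$. The homomorphism $\sigma\colon\Gamma\to\Sigma_3$ lifts to an
injection $\Gamma\to\Sigma_4$, whose image is the normal four-group if $\sigma$ is
trivial and a non-normal one otherwise. All embeddings of $\Gamma$ in $\PGL_2(k)$ are
conjugate, so the injection is $\gamma\mapsto c\gamma c^{-1}$ for some $c$. If
$\tilde\gamma\in\tilde\Gamma$ lies over $\gamma$, then the image of
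$(\tilde\gamma,c\tilde\gamma c^{-1})$ in $E$ depends only on $\gamma$, and this is the
required lifting.
\end{proof}

Suppose that $F'\supseteq k_1$ carries a real valuation extending $v$, and use a bar for
residues. As the value group is divisible there are reduction maps
$F'^*/F'^{*m}\to\bar F'^*/\bar F'^{*m}$. Given a $G$-torsor over $F'$ we may take the
$a_i$ to be units, and we put $\bar L=\bar F'[\sqrt{\bar a_1},\sqrt{\bar a_2}]$. Suppose
that $\bar L$ is a field. Then the valuation extends uniquely to $L$, with residue field
$\bar L$, and $1,\sqrt{a_1},\sqrt{a_2},\sqrt{a_1}\sqrt{a_2}$ is a basis of the valuation
ring. We write $\bar z\colon\hat Q\to\bar L^*/\bar L^{*3}$ for the reduction of $z$. The
first part of the next lemma is the reason for passing from $H$ to $G$.

\begin{lemma}\label{constraints}
Suppose that the quaternion algebra $(\bar a_1,\bar a_2)$ is non-split over $\bar F'$.
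Then $\bar L$ is a field, and
\pt{i} $\bar z$ is trivial on $N$,
\pt{ii} $\dlog\bar z(\xi_f)\wedge\dlog\bar z(\eta_f)=0$ in $\Omega^2_{\bar L}$ for all
$f\in\cF$.
\end{lemma}

\begin{proof}
As $-1$ is a square, the hypothesis implies that $\bar a_1$ and $\bar a_2$ are independent
modulo squares. We may replace $F'$ by its henselisation, which does not change $\bar L$
or $\bar z$. The quaternion algebra attached to $\Gal(F')\to\Gamma\subset\PGL_2$ is
$(a_1,a_2)$, again because $-1$ is a square. It is non-split since its norm form has
anisotropic reduction.

Let $\varphi_j\colon\Gal(F')\to\Sigma_4\subset\PGL_2$ be given by the $j$th factor
$G\to E$. As $E$ acts linearly on $M_2$, the algebra attached to $\varphi_j$ is also
$(a_1,a_2)$. The value group being divisible, the inertia group is a normal pro-$3$
subgroup of $\Gal(F')$. If its image under $\varphi_j$ were non-trivial, the image of
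$\varphi_j$ would lie in the normaliser of a subgroup of order $3$ of $\Sigma_4$. That
normaliser is isomorphic to $\Sigma_3$ and lifts to $\GL_2$, so the algebra would be
split. Hence inertia maps trivially to $\Sigma_4$. It also maps trivially to $\Gamma$, and
so to $\Delta_{\chi_j}$. Thus $z(n_j)$ becomes a cube in an unramified extension of $L$,
and $\bar z(n_j)$ becomes a cube in a separable extension of $\bar L$. In characteristic
$3$ this means that it is already a cube.

For ii) represent $z(\xi_f)$ and $z(\eta_f)$ by units $a$ and $b$. We may assume that
$\bar a$ is not a cube. Then $L(\sqrt[3]a)/L$ has a purely inseparable residue extension
of degree $3$. As the cubic symbol $(a,b)$ vanishes, $b$ is the norm of an element $c$ of
$L(\sqrt[3]a)$, necessarily a unit. Therefore $\bar b=\bar c^{\,3}\in\bar L^3(\bar a)$, and
$d\bar b$ is a multiple of $d\bar a$.
\end{proof}

We next show that these two conditions leave no room for a rational deformation. Let
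$R=\kappa[t]_{(t)}$, let $b_1,b_2\in R^*$ satisfy $b_i(0)=w_i$, and put
$R'=R[\sqrt{b_1},\sqrt{b_2}]$. This is a discrete valuation ring with uniformiser $t$, on
which $\Gamma$ acts. We identify its residue field with $\kappa'$ by
$\sqrt{b_i}\mapsto y_i$.

\begin{lemma}\label{rigidity}
Let $\zeta\colon\hat Q/N\to R'^*/R'^{*3}$ be a $\Gamma$-equivariant homomorphism. Assume
that for every $f\in\cF$ the classes $\zeta(\xi_f)$ and $\zeta(\eta_f)$ reduce modulo $t$
to those of $f$ and $1-f$, and that $\dlog\zeta(\xi_f)\wedge\dlog\zeta(\eta_f)=0$. Then
there is an equivariant $R$-isomorphism $R'\cong\kappa'[t]_{(t)}$ under which
$\zeta(\xi_f)=f$ and $\zeta(\eta_f)=1-f$ for all $f\in\cF$.
\end{lemma}

\begin{proof}
We identify $\hat Q/N$ with its image in $k(S)^*/k(S)^{*3}$. For a function $g$ whose
class lies in that image, put $\omega(g)=\dlog\zeta(g)$. This is an element of the free
$R'$-module $\Omega^1_{R'/\kappa_1}$, and it is additive and equivariant in $g$.

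Let $f\in\cM$. Then $df\ne0$ in $\Omega^1_{\kappa'}$. The form $\omega(f)-\omega(1-f)$
restricts at $t=0$ to $df/(f(1-f))$, so it is not divisible by $t$. As $\omega(f)$ and
$\omega(1-f)$ are proportional, there is a unique $\hat f\in R'$ with
\begin{equation}\label{hat}
\hat f\,\omega(f)+(1-\hat f)\,\omega(1-f)=0,
\end{equation}
and $\hat f$ reduces to $f$ modulo $t$. In other words $\omega(1-f)=c_f\,\omega(f)$, where
$c_f$ is the unit given by $1-c_f^{-1}=\hat f^{-1}$.

Let $(f,g)\in\cP$. The forms $\omega(f)$ and $\omega(g)$ are linearly independent, as their
restrictions to $t=0$ are. For $h=(1-f)/(1-fg)$ we have $1-h=f(1-g)/(1-fg)$, and hence
\begin{align*}
\omega(h)&=(c_f-c_{fg})\,\omega(f)-c_{fg}\,\omega(g),\\
\omega(1-h)&=(1-c_{fg})\,\omega(f)+(c_g-c_{fg})\,\omega(g).
\end{align*}
Since $h\in\cF$, the determinant $c_fc_g-c_{fg}(c_f+c_g-1)$ is zero. This can be rewritten
as $1-c_{fg}^{-1}=(1-c_f^{-1})(1-c_g^{-1})$, that is,
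\[
\widehat{fg}=\hat f\,\hat g.
\]
Going through $\cP$ we find $\widehat{s's^j}=\widehat{s'}\,\hat s^{\,j}$ for $j\le4$, and
then $\widehat{s^4}=\hat s^{\,4}$. The symmetry of (\ref{hat}) in $f$ and $1-f$, applied
to $y_i^4=1-x_i^4$, now gives
\[
\hat x_i^{\,4}+\hat y_i^{\,4}=1.
\]

By uniqueness in (\ref{hat}), $\hat x_i$ is $\Gamma$-invariant. For $\gamma\in\Gamma$ the
quotient $\gamma(\hat y_i)/\hat y_i$ is then a fourth root of unity, and reducing modulo
$t$ shows that it equals $\gamma(y_i)/y_i$. Thus $(\hat x_i,\hat y_i^{\,2})$ is a
$\kappa(t)$-point of the curve $w^2=1-x^4$. This curve has genus one, so the point is
constant, equal to its value $(x_i,w_i)$ at $t=0$. It follows that $y_i\mapsto\hat y_i$
defines an equivariant isomorphism $\kappa'[t]_{(t)}\to R'$ which is the identity on the
residue field. Under it $\hat f=f$ for all $f\in\cM$.

Finally, let $\varpi$ be a uniformiser at a closed point of $\A^1_{\kappa'}$. As $\kappa_1$
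is perfect, $d\varpi$ is part of a basis of the differentials over $\kappa_1$ of the local
ring, so we may take residues of forms with logarithmic poles there. For $f\in\cM$ let
$m,m'\in\F_3$ be the orders of $\zeta(f)$ and $\zeta(1-f)$ at the point. The residue of
(\ref{hat}) is $fm+(1-f)m'=0$. Since $f\notin\F_3$, this forces $m=m'=0$. Hence $\zeta(f)$
and $\zeta(1-f)$ are represented by constants, and setting $t=0$ identifies them with $f$
and $1-f$. The other elements of $\cF$ follow by multiplicativity.
\end{proof}

\begin{proposition}\label{nopath}
There is no $G$-torsor over an open subset of $\PP^1_F$ containing $0$ and $\infty$ whose
fibre at $0$ is $\cT_0$ and whose fibre at $\infty$ is trivial.
\end{proposition}

\begin{proof}
For $\rho\in\R$ let $v_\rho$ be the valuation of $F(t)$ given by
$v_\rho(\sum c_it^i)=\min_i(v(c_i)+i\rho)$. Its residue field is $\kappa(t_\rho)$, where
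$t_\rho$ is the residue of $t/c$ for some $c\in k_1$ with $v(c)=\rho$. For fixed
$g\in F(t)^*$ the function $\rho\mapsto v_\rho(g)$ is continuous. We need two further
observations.
\begin{enumerate}
\item[(a)] If $g$ is regular at $0$, then $v_\rho(g-g(0))>0$ for $\rho\gg0$. The same holds
at $\infty$ for $\rho\ll0$.
\item[(b)] If $v_0(g)\ge0$ and the residue $\bar g\in\kappa(t)$ lies in $R$, then for all
small $\rho>0$ we have $v_\rho(g)\ge0$, and the residue of $g$ at $v_\rho$ is $\bar g(0)$.
\end{enumerate}
The first is clear. For the second, write $g=g_1/g_2+m$ with $v_0(m)>0$, where $g_1$ and
$g_2$ are polynomials with integral coefficients and $g_2(0)$ is a unit.

Suppose that there is a torsor as in the statement, and let $L$ and $z$ be the invariants
of its generic fibre. Let $\cR$ be the set of those $\rho$ for which the reduction at
$v_\rho$ admits an equivariant $\kappa(t_\rho)$-isomorphism $\bar L\cong\kappa'(t_\rho)$
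taking $\bar z(\xi_f)$ and $\bar z(\eta_f)$ to $f$ and $1-f$, for all $f\in\cF$.
Equivalently, $\rho\in\cR$ when one can choose the $\sqrt{a_i}$, and representatives of
$z(\xi_f)$ and $z(\eta_f)$, so that the following hold modulo the maximal ideal of
$v_\rho$: the $a_i$ are congruent to the $w_i$, and the coordinates of the representatives
in the basis $1,\sqrt{a_1},\sqrt{a_2},\sqrt{a_1}\sqrt{a_2}$ are congruent to those of
$f,1-f\in L_0$ in the basis $1,y_1,y_2,y_1y_2$. For given choices these are finitely many
strict inequalities, so $\cR$ is open.

Over the local ring at $0$ we can make the choices so that the congruences become
equalities at $t=0$. By (a), $\cR$ therefore contains all $\rho\gg0$. Over the local ring
at $\infty$ we can arrange that $a_i(\infty)=1$, so $\cR$ contains no $\rho\ll0$. Hence
there is a largest real number outside $\cR$. After rescaling $t$ we may assume that it
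is $0$, and we shall reach a contradiction by showing that $0\in\cR$.

We may write $a_i=t^{e_i}a_i'$, where $e_i$ is $0$ or $1$ and $a_i'$ is a unit at $v_0$
with residue $b_i\in R^*$. By (b), for small $\rho>0$ the reduction of $a_i$ at $v_\rho$ is
$t_\rho^{e_i}b_i(0)$ modulo squares. Since $\rho\in\cR$, it is also $w_i$ modulo squares.
Thus $e_i=0$, and after multiplying $a_i$ by a square we have $b_i(0)=w_i$. The residue
field of $L$ at $v_0$ is then the fraction field of the ring $R'$ above. The algebra
$(b_1,b_2)$ is non-split over $\kappa(t)$, because its norm form is anisotropic modulo $t$.
So Lemma \ref{constraints} applies at $v_0$.

In the same way, represent each of the classes $z(\xi_f)$ and $z(\eta_f)$ by an element
$t^eg$, where $0\le e\le2$ and $g$ is a unit at $v_0$ with residue $\bar g\in R'^*$. We
apply (b) to the coordinates of all these $g$ and fix a sufficiently small $\rho>0$. If the
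residue field of $L$ at $v_\rho$ is identified with $\kappa'(t_\rho)$ by
$\sqrt{a_i}\mapsto y_i$, then the reduction of $t^eg$ is $t_\rho^e\,\bar g(0)$. Any other
equivariant identification differs from this one by an element of $\Gamma$. As
$\rho\in\cR$, we may therefore change the signs of the $\sqrt{a_i}$ so that in every case
$e=0$ and $\bar g(0)$ equals $f$, respectively $1-f$, modulo cubes.

The reduction $\bar z$ at $v_0$ now takes its values in $R'^*/R'^{*3}$, and by Lemma
\ref{constraints} it satisfies all the hypotheses of Lemma \ref{rigidity}. The conclusion
of that lemma says that $0\in\cR$.
\end{proof}

Recall that a variety is \emph{retract rational} if the identity of some dense open subset
factors through an open subset of an affine space. Stably rational varieties are retract
rational (cf.\ \cite{Sa2}).

\begin{theorem}\label{irrational}
For no faithful representation $V$ of $G$ is $V/G$ retract rational. In particular
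$k(V)^G$ is not stably rational over $k$.
\end{theorem}

\begin{proof}
Suppose that the identity of a dense open $X\subseteq V/G$ factors as $X\to W\to X$, with
$W$ open in $\A^n$. After shrinking $X$ and $W$ we may assume that $V\to V/G$ is a
$G$-torsor over $X$. The twist of $V$ by any $G$-torsor over $F$ is a vector space, so its
rational points are dense, and the torsor is the fibre over some point of $X(F)$. Pulling
back along $W\to X$ we obtain a $G$-torsor over $W$ which has both $\cT_0$ and the trivial
torsor among its fibres over $W(F)$. Its restriction to the line through the two points
contradicts Proposition \ref{nopath}.
\end{proof}

\section{Relations with other invariants}

Let $\mathrm{SBir}_k$ be the set of stable birational classes of varieties, and filter
$\Kst$ by dimension. The link with Noether's problem proposed in \cite[\S6]{Ek2} passes
through the map $\Z[\mathrm{SBir}_k]\to\operatorname{gr}^0\Kst$ which takes $X$ to the
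leading term of $\{X\}\LL^{-\dim X}$.

\begin{corollary}
Let $G$ be the group constructed above and $V$ a faithful representation of it.
\pt{i} The non-zero element $[V/G]-[\operatorname{Spec}k]$ lies in the kernel of
$\Z[\mathrm{SBir}_k]\to\operatorname{gr}^0\Kst$.
\pt{ii} Of the six properties in \cite[\S9]{To}, $\B G$ has all except stable rationality.
That is, it has class $1$, it is mixed Tate, it has the Chow Künneth and weak Chow Künneth
properties, and its birational motive is trivial. In particular all unramified cohomology
of $k(V)^G$ is trivial.
\pt{iii} Every Sylow subgroup of $G$ has a generic Galois extension over $k$, but $G$ has
none.
\pt{iv} For every finite group $G_0$ there is a finite group $G_1$ with
$\{\B G_1\}=\{\B G_0\}$ whose invariant fields are not retract rational.
\end{corollary}

\begin{proof}
If $n=\dim V$, then $\{[V/G]\}=\LL^n\{\B G\}=\LL^n$, and $[V/G]$ agrees with $V/G$ outside
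closed substacks of smaller dimension. This gives i). It is shown in \cite{To} that the
mixed Tate property implies the Chow Künneth property, hence the weak one, and that the
latter implies triviality of the birational motive and of unramified cohomology. This
gives ii). Part iii) follows because a finite group has a generic Galois extension over an
infinite field exactly when its invariant fields are retract rational \cite{Sa2}. For iv)
take $G_1=G_0\times G$. Proposition \ref{nopath} holds for $G_1$ and the torsor induced
from $\cT_0$, as one sees by projecting to $G$, and the proof of Theorem \ref{irrational}
applies.
\end{proof}

\begin{remark}
\leavevmode
\pt{i} For suitable $V$ and every prime $p$, the variety $V/G$ has a cover of degree prime
to $p$ by a rational variety. It is thus $p$-retract rational in the sense of Merkurjev
\cite{Me} for all $p$. For tori and for classifying spaces of groups of multiplicative type
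this would imply retract rationality \cite{Sc3}. One can see in the proof how each prime
alone loses the obstruction: a quadratic extension of $F$ splits the quaternion algebra,
and an extension of odd degree kills the Kummer classes.
\pt{ii} The construction depends on having two primes, and we do not know whether there is
a $p$-group with $\{\B G\}=1$ for which Noether's problem over $\C$ has a negative answer.
The computation of the class also depends on inverting $\LL$ and the $\LL^n-1$. It does not
decide whether an equality $\{V/G\}=\LL^n$ in the unlocalised Grothendieck ring of
varieties forces $V/G$ to be stably rational.
\end{remark}

\begin{thebibliography}{Bog}

\bibitem[AV]{AV} E.~Ambrosi and D.~Valloni, \emph{Reduction modulo $p$ of the Noether
problem}, arXiv:2302.04153.

\bibitem[BL]{BL} E.~Becerra and E.~Lupercio, \emph{Additive torsion in the Grothendieck ring
of varieties}, arXiv:2612.41640.

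\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$p$-adic étale cohomology}, Publ. Math. IHÉS
\textbf{63} (1986), 107--152.

\bibitem[Bog]{Bog} F.~Bogomolov, \emph{The Brauer group of quotient spaces by linear group
actions}, Math. USSR Izv. \textbf{30} (1988), 455--485.

\bibitem[BT]{BT} F.~Bogomolov and Yu.~Tschinkel, \emph{Milnor $K_2$ and field
homomorphisms}, Surveys in Differential Geometry \textbf{13} (2009), 223--244.

\bibitem[Bor]{Bor} L.~Borisov, \emph{The class of the affine line is a zero divisor in the
Grothendieck ring}, J. Algebraic Geom. \textbf{27} (2018), 203--209.

\bibitem[CK]{CK} H.~Chu and M.~Kang, \emph{Rationality of $p$-group actions}, J. Algebra
\textbf{237} (2001), 673--690.

\bibitem[Ek1]{Ek1} T.~Ekedahl, \emph{The Grothendieck group of algebraic stacks}, in:
Perspectives on four decades of algebraic geometry, Vol.~1, Progr. Math. \textbf{351}
(2025), 233--261; arXiv:0903.3143.

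\bibitem[Ek2]{Ek2} T.~Ekedahl, \emph{A geometric invariant of a finite group},
arXiv:0903.3148.

\bibitem[Fl]{Fl} M.~Florence, \emph{Zéro-cycles de degré un sur les espaces homogènes}, Int.
Math. Res. Not. (2004), 2897--2914.

\bibitem[Ga]{Ga} Ganz, \emph{Square-zero classes of infinite order in the dimension
completion of the Grothendieck ring of varieties}, preprint, Hexagon 2612.05881 (2026).

\bibitem[Ko]{Ko} J.~Kollár, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8}
(1995), 241--249.

\bibitem[Ma]{Ma} I.~Martino, \emph{The Ekedahl invariants for finite groups},
arXiv:1312.0476.

\bibitem[Me]{Me} A.~Merkurjev, \emph{Versal torsors and retracts}, Transform. Groups
\textbf{25} (2020).

\bibitem[OA]{OA} OpenAI, \emph{Reconstruction from Milnor K-theory modulo the
characteristic}, preprint (2026), github.com/openai/math.

\bibitem[Pa]{Pa} T.~P\u{a}durariu, \emph{Groups of order $p^3$ are mixed Tate},
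arXiv:1503.04235.

\bibitem[Rö]{Ro} K.~Rökaeus, \emph{The class of a torus in the Grothendieck ring of
varieties}, Amer. J. Math. \textbf{133} (2011), 939--967.

\bibitem[Sa1]{Sa1} D.~Saltman, \emph{Noether's problem over an algebraically closed field},
Invent. Math. \textbf{77} (1984), 71--84.

\bibitem[Sa2]{Sa2} D.~Saltman, \emph{Retract rational fields and cyclic Galois extensions},
Israel J. Math. \textbf{47} (1984), 165--215.

\bibitem[Sc1]{Sc1} F.~Scavia, \emph{Motivic classes of classifying stacks of finite groups
and unramified cohomology}, arXiv:2003.06995.

\bibitem[Sc2]{Sc2} F.~Scavia, \emph{On the mixed Tate property and the motivic class of the
classifying stack of a finite group}, arXiv:2003.10683.

\bibitem[Sc3]{Sc3} F.~Scavia, \emph{Retract rationality and algebraic tori}, Canad. Math.
Bull. \textbf{63} (2020).

\bibitem[St]{A1} \emph{Stably $\mathbb{A}^1$-connected varieties that are not
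$\mathbb{A}^1$-connected}, preprint, arXiv:2612.25123.

\bibitem[To]{To} B.~Totaro, \emph{The motive of a classifying space}, Geom. Topol.
\textbf{20} (2016), 2079--2133.

\end{thebibliography}

\end{document}
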